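\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsfonts,amsthm}
\usepackage[margin=1.4in]{geometry}
\makeatletter
\@namedef{subjclassname@2020}{\textup{2020} Mathematics Subject Classification}
\makeatother
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem*{mainthm1}{Theorem 1}
\newtheorem*{mainthm2}{Theorem 2}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\I}{\mathcal{I}}

\title[Minimal surfaces in $\R^4$ with density two]{Minimal surfaces in $\R^4$ with density two:\\ Non-uniqueness of Scherk towers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53A10, 53C42, 31A15}
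\keywords{Scherk surface, desingularization, minimal surface, equilibrium measure, high codimension}

\begin{document}

\begin{abstract}
In this paper, we construct connected, properly embedded minimal surfaces in $\R^4$ whose tangent cone at infinity consists of four half-planes with a common edge. In $\R^3$, the only such surfaces are the singly periodic surfaces of Scherk, by theorems of Meeks--Wolf and Bi. We show that this rigidity fails for every such cone in $\R^4$. If the cone spans $\R^4$, each bi-infinite word in three letters with no immediate repetition gives a surface, and we obtain a continuum of pairwise non-similar examples. If the cone is a pair of planes meeting along a line, we construct a tower of infinite genus that extends along only half of that line.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Scherk's singly periodic surface is the basic model for removing a curve of intersection between two minimal surfaces. For example, the Costa--Hoffman--Meeks surfaces of large genus resemble a catenoid and a plane joined along a circle by a Scherk tower \cite{HM}. In $\R^3$, no other model exists. Meeks conjectured that a connected, properly immersed minimal surface with density less than three at infinity is a plane, a catenoid, or a Scherk surface. Meeks and Wolf \cite{MW} proved this for surfaces with infinite symmetry group, and Bi \cite{Bi} recently proved the full conjecture. In particular, two intersecting planes in $\R^3$ have exactly one connected desingularization, up to rigid motion and scaling.

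Much less is understood in higher codimension. Lee and Yeon \cite{LY1,LY2} studied the desingularization of the Lagrangian catenoid and the plane through its waist circle in $\R^4$, and found strong obstructions. In \cite{LY3}, they built analogues of the Costa--Hoffman--Meeks surfaces in $\R^5$ and raised the question of whether local models other than the classical Scherk surfaces arise in higher codimension. Our subject is the supply of such models.

Along a curve where four minimal sheets meet, the tangent cone is a stationary union of four half-planes. If these are distinct, the cone is congruent to
\begin{align}\label{cone}
\mathbf{C}_a:=\left\{(x,\epsilon_1a_1y,\epsilon_2a_2y,\epsilon_3a_3y)\ \middle|\ x\in\R,\ y\geq0,\ \epsilon_j=\pm1,\ \epsilon_1\epsilon_2\epsilon_3=1\right\}
\end{align}
for a unit vector $a=(a_1,a_2,a_3)$ with $a_1,a_2>0$ and $a_3\geq0$. When $a_3=0$, this is a pair of planes meeting along a line. When $a_3>0$, it spans $\R^4$. A minimal surface with tangent cone $\mathbf{C}_a$ at infinity has density two, that is, area growth $2\pi R^2$.

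To our knowledge, two kinds of connected examples were known, both periodic. First, Scherk's surfaces can be deformed into $\R^4$ by using the harmonic conjugate of a coordinate function; see \cite{HL}. Second, Karpukhin, Kusner, McGrath, and Stern \cite[Theorem 1.4]{KKMS} recently found a non-orientable singly periodic surface of density two in $\R^4$, as a blow-up limit of closed minimal surfaces in $\mathbb{S}^4$. Their example is the closest precedent for this work.

We show that the models are far more numerous. By a \emph{word}, we mean a sequence $\omega\in\{1,2,3\}^{\Z}$ with $\omega_n\neq\omega_{n+1}$ for all $n$. Two words are \emph{equivalent} if they differ by a shift, a reversal, and a permutation of the letters. Two surfaces are \emph{similar} if they differ by a rigid motion and scaling.

\begin{mainthm1}[Theorem \ref{thm1}]
Suppose that $a_1,a_2,a_3>0$. For every word $\omega$, there is a connected, properly embedded minimal surface $\Sigma_\omega\subset\R^4$ of infinite genus whose tangent cone at infinity is $\mathbf{C}_a$. Inequivalent words give non-similar surfaces. The surface $\Sigma_\omega$ is singly periodic if $\omega$ is periodic, and has finite symmetry group otherwise.
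\end{mainthm1}

Thus a single cone has a continuum of different desingularizations, and the cone may be arbitrarily close to a pair of planes. The periodic words give surfaces with four Scherk ends whose quotients have every non-orientable genus, and their number grows exponentially with the genus (Corollary \ref{count}). We expect, but do not prove, that the surface of \cite{KKMS} corresponds to the word $\cdots123123\cdots$ with $a_1=a_2=a_3$.

The cone of Meeks' conjecture, a pair of planes, is not covered by Theorem 1. Uniqueness fails for this cone too, although the cone lies in $\R^3$.

\begin{mainthm2}[Theorem \ref{thm2}]
For any two planes in $\R^4$ meeting along a line, there is a connected, properly embedded minimal surface of infinite genus whose tangent cone at infinity is their union, which lies in no hyperplane and is invariant under no nonzero translation.
\end{mainthm2}

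This surface is a Scherk tower that stops. Along one half of the line, the two planes are joined by a row of necks of bounded size. Along the other half, they move apart in the fourth dimension like the square root of the distance.

The idea of the construction is as follows. Four half-planes can be joined in pairs in three ways. A Scherk tower alternates between two of these pairings, and the third is not available in $\R^3$. The word $\omega$ prescribes the order in which the pairings occur along the axis. Imposing a symmetry group of order four, we describe a quarter of the surface by three positive harmonic functions on a half-plane, with boundary conditions given by a three-coloring of the real line. For periodic words, we find the coloring by minimizing a weighted sum of three logarithmic energies. We then bound the lengths of the colored intervals above and below, independently of the word, and pass to limits.

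Several ingredients come from earlier work. The half-plane description is modeled on the one used for symmetric surfaces in $\R^3$ (see \cite{MW,Bi}). Obtaining conformality by varying the conformal structure goes back to Douglas \cite{D}, and the variation in Lemma \ref{loop} is a classical device in the theory of equilibrium measures (see \cite{MR}). Minimal surfaces indexed by sequences were constructed in $\R^3$ by Mazet--Traizet \cite{MaT}, Morabito--Traizet \cite{MoT}, and Chen--Traizet \cite{CT}. Those examples do not have quadratic area growth.

We mention what is not proved here. The surface of Theorem 2 is non-orientable, as is $\Sigma_\omega$ whenever all three letters occur. We do not know whether uniqueness survives among orientable surfaces, or whether a word determines its surface. We also do not settle the existence question of \cite{LY1,LY2} for three prescribed planar ends.

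The paper is organized as follows. Section \ref{sec2} reduces the construction to a problem about harmonic functions. Section \ref{sec3} solves this problem for periodic words. Section \ref{sec4} contains the uniform estimates and the proof of Theorem 1. Theorem 2 is proved in Section \ref{sec5}.

\section{Weierstrass Representation for Symmetric Towers}\label{sec2}

\subsection{Balanced triples}
We write $p=(p_0,p_1,p_2,p_3)$ for points of $\R^4$ and call the $p_0$-axis \emph{the axis}. For $j=1,2,3$, let $P_j$ be the $(p_0,p_j)$-plane, and let $r_j$ be the half-turn about $P_j$, which changes the signs of the other two coordinates. Then $\Gamma:=\{1,r_1,r_2,r_3\}$ is a group, and $r_1r_2r_3=1$.

Consider a stationary union of four half-planes bounded by the axis. Their unit conormals $v_1,\dots,v_4$ have sum zero. It follows that $v_1+v_2$, $v_1+v_3$, $v_1+v_4$ are mutually orthogonal. Taking coordinate axes along these vectors gives the normal form (\ref{cone}).

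Let $\HH:=\{\zeta=x+iy\ |\ y>0\}$. We will repeatedly use Harnack's inequality: a nonnegative harmonic function $v$ on $\HH$ satisfies
\begin{align}\label{harnack}
|\nabla v|\leq \frac{v}{y}.
\end{align}
In particular, $v/y$ is nonincreasing in $y$.

A \emph{coloring} consists of a nonempty closed discrete subset of $\R$, whose points are called \emph{junctions}, and a color in $\{1,2,3\}$ for each complementary interval, such that adjacent intervals have different colors. Let $A_j$ be the union of the open intervals of color $j$, and let $E_j:=\R\setminus A_j$. If all the intervals are bounded, their colors form a word.

Let $a\in\R^3$ be a unit vector with nonnegative entries. A \emph{balanced triple of type $a$} for a coloring is a triple $u=(u_1,u_2,u_3)$ of continuous functions $u_j:\C\to[0,\infty)$ with the following properties:
\begin{itemize}
\item[(B1)] $u_j(\overline\zeta)=u_j(\zeta)$, $u_j=0$ on $E_j$, and $u_j$ is harmonic on $\C\setminus E_j$.
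\item[(B2)] On $\HH$, the function $h_j:=u_j-a_jy$ is nonnegative, and the holomorphic function $\phi_j:=\partial_yu_j+i\partial_xu_j$ has positive real part.
\item[(B3)] $\phi_1^2+\phi_2^2+\phi_3^2\equiv1$ on $\HH$.
\end{itemize}
By (B2) and the maximum principle, $u_j>0$ on $\C\setminus E_j$. We call $u$ \emph{bounded} if each $h_j$ is bounded on $\HH$. These notions are preserved by horizontal translations and by the scalings $u\mapsto\lambda u(\cdot/\lambda)$.

Given a balanced triple, define
\begin{align*}
X(\zeta):=\left(x,u_1(\zeta),u_2(\zeta),u_3(\zeta)\right)\quad(\zeta\in\overline\HH),\qquad \Sigma(u):=\bigcup_{\gamma\in\Gamma}\gamma X(\overline\HH).
\end{align*}
The Weierstrass data of $X$ are $(1,-i\phi_1,-i\phi_2,-i\phi_3)\,d\zeta$. Hence (B3) says that $X$ is a conformal minimal immersion on $\HH$.

\begin{prop}\label{surface}
$\Sigma(u)$ is a connected, properly embedded minimal surface without boundary, and it lies in no hyperplane. It is non-orientable if all three colors occur, and it has infinite genus if there are infinitely many junctions.
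\end{prop}

\begin{proof}
Let $S$ be the surface obtained from $\overline\HH\times\Gamma$ by identifying $(x,\gamma)$ with $(x,\gamma r_j)$ whenever $x\in\overline{A_j}$. It is connected, since any two of the $r_j$ generate $\Gamma$. The map $(\zeta,\gamma)\mapsto\gamma X(\zeta)$ descends to $S$. It is proper because $|X(\zeta)|\geq|\zeta|$ by (B2).

Across an interval of color $j$, the function $u_j$ extends harmonically by even reflection and the other two by odd reflection. Thus the formula $X(\overline\zeta)=r_jX(\zeta)$ extends $X$ as a conformal harmonic map. This extension is an immersion, since its first coordinate is $x$.

Next, let $t$ be a junction with color $i$ on its left and color $j$ on its right. Put $\zeta=t+w^2$, with $w$ in the first quadrant. The formulas
\begin{align*}
X(\overline w)=r_jX(w),\qquad X(-\overline w)=r_iX(w)
\end{align*}
extend $X$ to a bounded conformal harmonic map on a punctured disk, and hence on the disk. This disk is a chart of $S$. The $j$-th coordinate is positive on $\{\re w>0\}$ and vanishes on $\{\re w=0\}$. The $i$-th coordinate is positive on $\{\operatorname{Im}w>0\}$ and vanishes on $\{\operatorname{Im}w=0\}$. By Hopf's lemma, the differential has rank two at $w=0$.

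We now check injectivity. The map $X$ is injective on $\overline\HH$, because each $u_j$ is strictly increasing in $y$. The four sets $\gamma X(\HH)$ lie over four different open octants of the $(p_1,p_2,p_3)$-space. For $x\in A_j$, the point $X(x)$ lies in $P_j$ and off the axis, so its stabilizer in $\Gamma$ is $\{1,r_j\}$. Junctions are sent to the axis. Therefore $S$ is properly embedded, with image $\Sigma(u)$. For $\zeta\in\HH$, the four points $\gamma X(\zeta)$ affinely span $\{p_0=x\}$, so $\Sigma(u)$ spans $\R^4$.

Suppose that $S$ is oriented. Let $\epsilon(\gamma)=\pm1$ compare its orientation on $\HH\times\{\gamma\}$ with that of $\HH$. Then $\epsilon(\gamma r_j)=-\epsilon(\gamma)$ for each color $j$ that occurs. Since $r_1r_2r_3=1$, not all three colors can occur.

Finally, take a compact interval $J$ containing $m\geq1$ junctions, none at its endpoints. The part of $S$ over $J\times[0,1]$ is connected and has at most four boundary curves. It retracts onto a graph with $m$ vertices and $2(m-1)$ edges, so its Euler characteristic is $2-m$. Its genus therefore tends to infinity with $m$.
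\end{proof}

\subsection{Tangent cones and similarity}

\begin{lemma}\label{tangent}
Suppose that, for each $j$, either $h_j$ is bounded, or $a_j=0$ and $u_j=2\re\sqrt{-\zeta}$. Then $R^{-1}\Sigma(u)\to\mathbf{C}_a$ as varifolds when $R\to\infty$, each of the four half-planes having multiplicity one.
\end{lemma}

\begin{proof}
In both cases $h_j=o(|\zeta|)$. We claim that
\begin{align*}
\int_{\HH\cap\{|\zeta|<R\}}|\nabla h_j|^2=O(R).
\end{align*}
In the second case, this holds because $|\nabla h_j|^2=1/|\zeta|$. In the first case, (\ref{harnack}) gives $|\nabla h_j|\leq C/y$, which handles the region $y\geq1$. The function $u_j$ is nonnegative and subharmonic on $\C$ and is bounded on $\{|y|\leq2\}$, so Caccioppoli's inequality handles the region $y\leq1$.

It follows that $R^{-1}X(R\zeta)\to(x,ya)$ uniformly and strongly in $W^{1,2}$ on bounded subsets of $\HH$. Together with $|X(\zeta)|\geq|\zeta|$, this gives the varifold convergence.
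\end{proof}

\begin{lemma}\label{similar}
Let $u$ and $u'$ be bounded balanced triples of type $a$, where $a_1,a_2,a_3>0$. Any similarity $F$ taking $\Sigma(u)$ to $\Sigma(u')$ preserves the axis and permutes the planes $P_1,P_2,P_3$. Its restriction to the axis takes the coloring of $u$ to that of $u'$, up to this permutation of the colors.
\end{lemma}

\begin{proof}
Write $F(p)=\lambda Ap+b$, where $A\in O(4)$. Both surfaces are at finite Hausdorff distance from $\mathbf{C}_a$, so $A\mathbf{C}_a=\mathbf{C}_a$. Hence $A$ preserves the axis and permutes the four conormals. The sums of two distinct conormals are the vectors $\pm2a_je_j$, where $e_j$ is the unit vector in the $p_j$-direction. Thus $A$ permutes the planes $P_j$.

If a translation by $v$ preserves $\Sigma(u')$, then $\pm v\in\mathbf{C}_a$. Since $p_1p_2p_3>0$ on $\mathbf{C}_a$ away from the axis, $v$ lies on the axis. Now $\Sigma(u')$ is invariant under the half-turns about both $P_j$ and $b+P_j$. Their composition is a translation orthogonal to $P_j$, and is therefore trivial. Thus $b\in P_j$ for every $j$, so $b$ lies on the axis.

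The last assertion follows because the coloring can be read from the surface. Indeed, $A_j$ is the set of $p_0$-coordinates of those points of $\Sigma(u)\cap P_j$ that are not on the axis.
\end{proof}

\subsection{A comparison function}
For a bounded interval $I=(\alpha,\beta)$, set
\begin{align*}
\Omega_I:=\C\setminus(\R\setminus I),\qquad B_I(\zeta):=\re\sqrt{(\zeta-\alpha)(\beta-\zeta)},
\end{align*}
using the principal square root. The function $B_I$ is continuous on $\C$, harmonic on $\Omega_I$, and zero on $\R\setminus I$. Moreover, $B_I-|y|$ is bounded.

\begin{lemma}\label{compare}
Let $v\geq0$ be continuous on $\C$ and harmonic on $\Omega_I$, and suppose that $v-b|y|$ is bounded for some $b>0$. Then $v\geq bB_I$, with equality if $v=0$ on $\R\setminus I$.
\end{lemma}

\begin{proof}
Apply the maximum principle to the bounded harmonic function $v-bB_I$ on $\Omega_I$.
\end{proof}

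\section{Periodic Towers}\label{sec3}
In this section, we prove the following existence result.

\begin{prop}\label{periodic}
Let $a_1,a_2,a_3>0$, and let $\omega$ be a word with $\omega_{n+N}=\omega_n$. There is a bounded, $2\pi$-periodic balanced triple of type $a$ whose coloring has word $\omega$ and $N$ junctions per period.
\end{prop}

We first minimize an energy over colorings in which intervals are allowed to shrink to points. We then show that a minimizer satisfies (B3), and that none of its intervals has shrunk.

\subsection{The minimization problem}
For a measure $\mu$ on $\mathbb{T}:=\R/2\pi\Z$, define its potential and energy by
\begin{align*}
U^\mu(\zeta):=\int\log\frac{1}{|e^{i\zeta}-e^{is}|}\,d\mu(s),\qquad \I(\mu):=\int U^\mu\,d\mu.
\end{align*}
We use the following standard facts (see \cite[Chapters 3 and 4]{R}). The energy is bounded below and weakly lower semicontinuous on probability measures. If $E\subset\mathbb{T}$ is a finite union of nondegenerate closed arcs, then $\I$ has a unique minimizer $\mu$ among probability measures on $E$, called the equilibrium measure. Its potential is continuous on $\C$ and satisfies $U^\mu\leq\I(\mu)$, with equality on $E$.

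For this measure, put
\begin{align}\label{martin}
M(\zeta):=y+2\left(\I(\mu)-U^\mu(\zeta)\right),\qquad \zeta=x+iy\in\C.
\end{align}
Since $U^\mu(\overline\zeta)=U^\mu(\zeta)-y$, we have $M(\overline\zeta)=M(\zeta)$. The function $M$ vanishes on the lift of $E$ to $\R$ and is harmonic elsewhere. On $\HH$, the function $M-y$ is nonnegative and bounded, and differentiation gives
\begin{align}\label{herglotz}
\Phi:=\partial_yM+i\partial_xM=\int\frac{1+e^{i(\zeta-s)}}{1-e^{i(\zeta-s)}}\,d\mu(s)=i\int\cot\frac{\zeta-s}{2}\,d\mu(s).
\end{align}
In particular, $\re\Phi>0$ on $\HH$. Near an interior point of $E$, odd reflection shows that $\Phi$ is smooth up to the real line, so $\mu$ has bounded density there.

A \emph{configuration} consists of a nondecreasing sequence $(t_n)_{n\in\Z}$ with $t_{n+N}=t_n+2\pi$, and probability measures $\mu_1,\mu_2,\mu_3$ on $\mathbb{T}$, such that
\begin{align*}
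\mu_{\omega_n}(I_n)=0\quad\text{for all }n,\qquad\text{where }I_n:=(t_n,t_{n+1}).
\end{align*}
The intervals $I_n$ may be empty. Modulo adding $2\pi$ to all the $t_n$, configurations form a compact space, with the weak topology on measures. The functional
\begin{align*}
\mathcal{F}:=a_1^2\I(\mu_1)+a_2^2\I(\mu_2)+a_3^2\I(\mu_3)
\end{align*}
is lower semicontinuous, and is finite at some configuration. It therefore has a minimizer.

At a minimizer, the measures have finite energy and hence no atoms. So at least two colors have nonempty intervals. Moreover, $\mu_j$ is the equilibrium measure of the complement of the intervals of color $j$, with its isolated points removed. Let $M_j$ and $\Phi_j$ be the associated functions (\ref{martin}) and (\ref{herglotz}).

\subsection{Conformality}

\begin{lemma}\label{loop}
At a minimizer, $a_1^2\Phi_1^2+a_2^2\Phi_2^2+a_3^2\Phi_3^2\equiv1$.
\end{lemma}

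\begin{proof}
Let $\xi$ be a smooth real function on $\mathbb{T}$. For small $\varepsilon$, the diffeomorphism $s\mapsto s+\varepsilon\xi(s)$, applied to all the $t_n$ and all three measures, produces another configuration. It changes the kernel $\log|e^{is}-e^{is'}|$ by a smooth function of $(\varepsilon,s,s')$. Differentiating $\mathcal{F}$ at $\varepsilon=0$, we obtain
\begin{align*}
\sum_{j=1}^3a_j^2\iint\cot\frac{s-s'}{2}\left(\xi(s)-\xi(s')\right)d\mu_j(s)\,d\mu_j(s')=0.
\end{align*}
By linearity, this also holds for complex $\xi$. Fix $\zeta\in\HH$ and take $\xi(s)=\cot\frac{\zeta-s}{2}$. By the addition formula for the cotangent, the integrand equals $1+\xi(s)\xi(s')$. Hence (\ref{herglotz}) gives
\begin{align*}
\sum_{j=1}^3a_j^2\left(1-\Phi_j(\zeta)^2\right)=0,
\end{align*}
which is the assertion, as $|a|=1$.
\end{proof}

\subsection{Nondegeneracy of the intervals}

\begin{lemma}\label{nocollapse}
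At a minimizer, every interval $I_n$ is nonempty.
\end{lemma}

\begin{proof}
Suppose not. Choose $p$ and $q\geq p+2$ such that $I_p$ and $I_q$ are nonempty and all the intervals between them are empty. If $\omega_{p+1}\neq\omega_q$, set $n:=p+1$.

If $\omega_{p+1}=\omega_q$, then $q\geq p+3$. In this case we move $t_{p+2},\dots,t_q$ to the midpoint of $I_q$. This splits $I_q$ into two intervals of the same color, so the same measures still form a minimizing configuration. We then set $n:=p+2$. Here and below, changes are repeated periodically.

In both cases, $t_n=t_{n+1}=:t$, the interval $I_{n-1}=(\alpha,t)$ is nonempty, and the nonempty intervals on both sides of $t$ have colors different from $j:=\omega_n$. Let $i:=\omega_{n-1}$. We move $t_n$ to $t-\varepsilon$ and modify $\mu_j$ and $\mu_i$. The third measure needs no change.

Let $\nu$ be the restriction of $\mu_j$ to $(t-\varepsilon,t)$, and let $\nu'$ be its translate by $\varepsilon$. We replace $\mu_j$ by $\mu_j-\nu+\nu'$. Near $t$, the potential $U^{\mu_j}$ is constant on $\R$ and $\mu_j$ has bounded density. Therefore
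\begin{align}\label{loss}
\I(\mu_j-\nu+\nu')-\I(\mu_j)=\I(\nu'-\nu)\leq C\varepsilon^2\log\frac1\varepsilon.
\end{align}

The measure $\mu_i$ may now charge $J:=[t-\varepsilon,t-\varepsilon/2]$. Let $\sigma$ be normalized Lebesgue measure on $J$. By Lemma \ref{compare},
\begin{align*}
2\left(\I(\mu_i)-U^{\mu_i}(s)\right)=M_i(s)\geq\sqrt{(s-\alpha)(t-s)}\geq c\sqrt\varepsilon\qquad(s\in J),
\end{align*}
with $c>0$ independent of $\varepsilon$. We replace $\mu_i$ by $(1-\varepsilon)\mu_i+\varepsilon\sigma$. The change in its energy is
\begin{align}\label{gain}
2\varepsilon\int U^{\mu_i}\,d(\sigma-\mu_i)+\varepsilon^2\I(\sigma-\mu_i)\leq-c\varepsilon^{3/2}+C\varepsilon^2\log\frac1\varepsilon.
\end{align}
By (\ref{loss}) and (\ref{gain}), the new configuration has smaller $\mathcal{F}$ when $\varepsilon$ is small. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{periodic}]
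By Lemma \ref{nocollapse}, a minimizer defines a coloring with word $\omega$. The functions $u_j:=a_jM_j$ satisfy (B1) and (B2), and the $h_j$ are bounded. Lemma \ref{loop} gives (B3).
\end{proof}

\section{Towers with an Arbitrary Word}\label{sec4}
To let the period tend to infinity, we need estimates that do not depend on the word. We obtain them by comparing the length of each interval with the positive harmonic function
\begin{align*}
W:=a_1h_1+a_2h_2+a_3h_3.
\end{align*}

\subsection{Estimates at a single interval}
A long interval makes $W$ large. Indeed, let $u$ be bounded, and let $I$ be an interval of color $j$ with length $\ell$ and midpoint $m$, where $a_j>0$. Lemma \ref{compare} gives $u_j(m+iy)\geq a_j\ell/2$, and hence
\begin{align}\label{long}
a_jh_j(m+iy)\geq a_j^2\left(\frac\ell2-y\right).
\end{align}
The main estimate is that a short interval makes $W$ small, regardless of the rest of the coloring.

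\begin{lemma}\label{short}
Let $u$ be a balanced triple, and let $I$ be an interval of its coloring with finite length $\ell$. There is a point $c\in I$ such that
\begin{align*}
W(c+iy)\leq4\sqrt{\ell y}\qquad\text{for all }y\geq\ell.
\end{align*}
\end{lemma}

\begin{proof}
Let $I=(\alpha,\beta)$ have color $j$. Since $u_j$ vanishes at the endpoints, it attains its maximum over $I$ at a point $c\in I$. We may assume that $c-\alpha\leq\ell/2$, the other case being symmetric. We first show that
\begin{align}\label{start}
|u(c+i\ell)|\leq3\ell.
\end{align}

For $k\neq j$, the function $u_k$ vanishes on $I$. So $\phi_k$ is real on $I$ and extends by reflection to a holomorphic function on $\Omega_I$ with positive real part. On the other hand, $\phi_j=i\partial_xu_j$ on $I$. Thus (B3) gives
\begin{align}\label{onI}
\sum_{k\neq j}\phi_k^2=1+(\partial_xu_j)^2\quad\text{on }I,\qquad\text{and so}\qquad\sum_{k\neq j}\phi_k(c)^2=1.
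\end{align}

The map $\psi(\zeta)=\sqrt{(\zeta-\alpha)/(\beta-\zeta)}$ takes $\Omega_I$ conformally onto the right half-plane, and takes $I$ onto the positive real axis. Applying Harnack's inequality to $\re\phi_k$ in this coordinate, we find for $\alpha<x<c$ that
\begin{align*}
\phi_k(x)\leq\phi_k(c)\frac{\psi(c)}{\psi(x)}\leq\phi_k(c)\sqrt{\frac{2(c-\alpha)}{x-\alpha}}.
\end{align*}
By (\ref{onI}), it follows that
\begin{align}\label{base}
u_j(c)\leq\int_\alpha^c\sqrt{\frac{2(c-\alpha)}{x-\alpha}}\,dx=2\sqrt2\,(c-\alpha)\leq\sqrt2\,\ell.
\end{align}

On the vertical line above $c$, (\ref{harnack}) gives
\begin{align*}
|\phi_k(c+iy)|\leq\frac{u_k(c+iy)}{y}\leq\phi_k(c)\qquad(k\neq j).
\end{align*}
Hence $\sum_{k\neq j}u_k(c+i\ell)^2\leq\ell^2$, and (B3) gives $|\phi_j(c+iy)|\leq\sqrt2$. With (\ref{base}), we obtain $u_j(c+i\ell)\leq2\sqrt2\,\ell$. This proves (\ref{start}).

We now propagate (\ref{start}) upward. Put
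\begin{align*}
m_k(y):=\frac{u_k(c+iy)}{y},\qquad\rho(y):=\sum_{k=1}^3m_k(y)^2.
\end{align*}
By (\ref{harnack}), $(\partial_xu_k)^2\leq m_k^2-(\partial_yu_k)^2$. Also,
\begin{align*}
(\partial_yu_k)^2=(m_k+ym_k')^2\geq m_k^2+2ym_km_k'.
\end{align*}
Taking the real part of (B3), we therefore obtain
\begin{align*}
1=\sum_{k=1}^3\left((\partial_yu_k)^2-(\partial_xu_k)^2\right)\geq\sum_{k=1}^3\left(2(\partial_yu_k)^2-m_k^2\right)\geq\rho+2y\rho'.
\end{align*}
This says that $\sqrt y\,(\rho-1)$ is nonincreasing. Since $\rho(\ell)\leq9$, we have $\rho(y)-1\leq8\sqrt{\ell/y}$ for $y\geq\ell$. Finally,
\begin{align*}
y^2\rho=y^2+2yW+\sum_{k=1}^3h_k^2\geq y^2+2yW,
\end{align*}
and the lemma follows.
\end{proof}

\subsection{Uniform bounds and compactness}
Set $f_j:=\phi_j-a_j=\partial_yh_j+i\partial_xh_j$. Then (B3) takes the form
\begin{align}\label{riccati}
2\sum_{j=1}^3a_jf_j=-\sum_{j=1}^3f_j^2.
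\end{align}
The left side is linear and the right side is quadratic. This forces $W$ to be almost constant above a definite height.

\begin{prop}\label{bounds}
Let $a_*:=\min_ja_j>0$ and $K:=1/(2a_*^2)$. After a scaling, every bounded balanced triple of type $a$ satisfies
\begin{align*}
0\leq h_j\leq2K+\frac{2}{a_*},
\end{align*}
and the length $\ell$ of each bounded interval of its coloring satisfies
\begin{align*}
\frac{1}{72K}\leq\ell\leq12K.
\end{align*}
\end{prop}

\begin{proof}
Taking the real part of (\ref{riccati}) and applying (\ref{harnack}) to each $h_j$ gives
\begin{align*}
|\partial_yW|\leq\frac{1}{2y^2}\sum_{j=1}^3h_j^2\leq\frac{KW^2}{y^2},\qquad\text{that is,}\qquad\left|\partial_y\frac1W\right|\leq\frac{K}{y^2}.
\end{align*}
Thus $1/W$ has a finite limit as $y\to\infty$ along each vertical line. Since $W$ is bounded, this limit is positive, and by (\ref{harnack}) it is independent of $x$. We scale so that it equals $1$. Then $|1/W-1|\leq K/y$, and so
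\begin{align}\label{pinch}
\frac23\leq W\leq2\qquad\text{for }y\geq2K.
\end{align}

This gives $h_j\leq2/a_*$ for $y\geq2K$. For $y\leq2K$, we use $h_j(x+iy)\leq u_j(x+2Ki)$. Next, (\ref{long}) and (\ref{pinch}) at height $y=2K$ give $\ell\leq4K+4/a_*^2=12K$. If $\ell\leq2K$, then Lemma \ref{short} and (\ref{pinch}) give $2/3\leq4\sqrt{2K\ell}$, which is the lower bound. If $\ell>2K$, the lower bound holds because $K\geq1$.
\end{proof}

We say that a sequence of colorings \emph{converges} to a coloring if the following holds on each bounded interval whose endpoints are not junctions of the limit: the number of junctions and the sequence of colors eventually agree with those of the limit, and the junctions converge.

\begin{lemma}\label{compact}
Let $u^m$ be balanced triples of types $a^m\to a$. Suppose that they are locally uniformly bounded on $\C$ and that their colorings converge. Then a subsequence converges locally uniformly on $\HH$ to a triple $u$. This is a balanced triple of type $a$ for the limit coloring, provided that $\partial_yu_j\not\equiv0$ for each $j$ with $a_j=0$.
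\end{lemma}

\begin{proof}
Near a real point that is not a junction of the limit, $u_j^m|_\HH$ extends harmonically by even or odd reflection for large $m$. Hence a subsequence converges locally uniformly away from the junctions, and the limit satisfies (B1) there.

At a junction $t$, use the coordinate $w=\sqrt{\zeta-t}$ and the reflections from the proof of Proposition \ref{surface}. Each $u_j$ becomes a bounded harmonic function on a punctured disk, odd across at least one coordinate axis. It therefore extends continuously with $u_j(t)=0$.

Condition (B3) and the inequalities $h_j\geq0$ and $\partial_yu_j\geq0$ pass to the limit. If $a_j>0$, then $\partial_yu_j\not\equiv0$ because $u_j\geq a_jy$. Thus $\partial_yu_j>0$ for all $j$, by the maximum principle.
\end{proof}

\subsection{Proof of Theorem 1}

\begin{thm}\label{thm1}
Let $a_1,a_2,a_3>0$. Every word $\omega$ is the word of a bounded balanced triple $u$ of type $a$, which can be chosen periodic if $\omega$ is periodic. The surfaces $\Sigma_\omega:=\Sigma(u)$ have all the properties stated in Theorem 1.
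\end{thm}

\begin{proof}
If $\omega$ is periodic, we apply Proposition \ref{periodic} with its least period.

For a general word, append to the block $\omega_{-m},\dots,\omega_m$ a letter different from both $\omega_{-m}$ and $\omega_m$, and repeat the result periodically. Proposition \ref{periodic} gives a bounded balanced triple $u^m$ for this word. We scale it as in Proposition \ref{bounds} and translate it so that the interval corresponding to $\omega_0$ begins at the origin. The lengths of all intervals then lie between two positive constants independent of $m$. A subsequence of the colorings therefore converges to a coloring with word $\omega$. The functions $h_j^m$ are uniformly bounded, so Lemma \ref{compact} gives a bounded balanced triple $u$ for this coloring.

By Proposition \ref{surface} and Lemma \ref{tangent}, $\Sigma_\omega$ is a connected, properly embedded minimal surface of infinite genus with tangent cone $\mathbf{C}_a$. By Lemma \ref{similar}, similar surfaces have equivalent words.

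The same lemma shows that the linear parts of the symmetries of $\Sigma_\omega$ lie in a finite group. If there are infinitely many symmetries, then one of them is a nonzero translation along the axis. This translation preserves the coloring, so $\omega$ is periodic.
\end{proof}

There is a continuum of words, and each equivalence class is countable. Thus each cone $\mathbf{C}_a$ spanning $\R^4$ is the tangent cone of a continuum of pairwise non-similar surfaces. For periodic words, we obtain the following count.

\begin{cor}\label{count}
Let $a_1,a_2,a_3>0$ and $g\geq1$. There is a properly embedded singly periodic minimal surface with tangent cone $\mathbf{C}_a$ whose quotient by its translation group has four Scherk ends and is non-orientable of genus $g$. As $g\to\infty$, there are at least
\begin{align*}
(1-o(1))\frac{2^g}{3(g+2)}
\end{align*}
pairwise non-similar such surfaces.
\end{cor}

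\begin{proof}
Let $\omega$ have least period $N:=g+2\geq3$. One example has a single letter $3$ in each period. Since $N\geq3$, all three letters occur, so $\Sigma_\omega$ is non-orientable.

By Lemma \ref{similar}, the translation group is generated by the period of the triple. The quotient has four ends. Each is asymptotic to a flat half-cylinder, because the $h_j$ converge exponentially to constants as $y\to\infty$. Adding a point at each end gives a closed surface with $N$ vertices, $2N$ edges, and $4$ faces. Its Euler characteristic is $4-N=2-g$.

There are $2^N+2(-1)^N$ words with period $N$, and all but $O(2^{N/2})$ of them have least period $N$. Each equivalence class contains at most $12N$ words, which gives the stated bound.
\end{proof}

\section{Desingularization of Two Planes}\label{sec5}
Two planes meeting along a line form a cone congruent to $\mathbf{C}_a$, with $a=(a_1,a_2,0)$ and $a_1,a_2>0$. The constants of Proposition \ref{bounds} degenerate as $a_3\to0$. We get around this by using a word in which the letter $3$ occurs only once, so that $u_3$ is explicit.

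\begin{thm}\label{thm2}
Let $a=(a_1,a_2,0)$, where $a_1,a_2>0$. There is a balanced triple $u$ of type $a$ with the following properties:
\begin{itemize}
\item[(1)] The half-line $(-\infty,0)$ has color $3$. The half-line $(0,\infty)$ is divided into intervals with alternating colors $1$ and $2$, whose lengths lie between two positive constants.
\item[(2)] The functions $h_1$ and $h_2$ are bounded, and $u_3=2\re\sqrt{-\zeta}$.
\end{itemize}
The surface $\Sigma(u)$ is non-orientable and has all the properties stated in Theorem 2.
\end{thm}

\subsection{Towers with one long gap}
Let $\omega_0=3$, and let $\omega_n$ be $1$ for odd $n$ and $2$ for even $n\neq0$. For $0<\varepsilon^2\leq1/2$, Theorem \ref{thm1} gives a bounded balanced triple with this word and of type
\begin{align*}
(b_1,b_2,\varepsilon),\qquad b_j:=a_j\sqrt{1-\varepsilon^2}.
\end{align*}
We scale and translate it so that the interval of color $3$ is $(-G,0)$, where $G:=4/\varepsilon^2$. In this subsection, $u_j$, $h_j$, $\phi_j$, and $f_j$ refer to this triple. By the equality case of Lemma \ref{compare},
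\begin{align}\label{explicit}
u_3=\varepsilon\re\sqrt{-\zeta(\zeta+G)},\qquad\phi_3^2=\varepsilon^2+\frac1\zeta-\frac1{\zeta+G}.
\end{align}
Define
\begin{align*}
V:=b_1h_1+b_2h_2,\qquad\theta:=\pi-\arg\zeta+\arg(\zeta+G),\qquad K:=\frac{1}{\min\{a_1,a_2\}^2}.
\end{align*}
The function $\theta$ is harmonic on $\HH$ and takes values in $(0,\pi)$. It vanishes on $(-G,0)$, and it is at least $\pi/2$ when $x\geq0$.

\begin{lemma}\label{gap}
If $G\geq130K$, then
\begin{align*}
\left|V-\frac\theta2\right|\leq\frac15\qquad\text{for }y\geq y_0:=90K.
\end{align*}
\end{lemma}

\begin{proof}
Let $D:=V-\theta/2$. By (B3) and (\ref{explicit}),
\begin{align*}
2(b_1f_1+b_2f_2)=-f_1^2-f_2^2-\frac1\zeta+\frac1{\zeta+G}.
\end{align*}
The real part of the sum of the last two terms is $\partial_y\theta$. Hence (\ref{harnack}) gives
\begin{align}\label{Dy}
|\partial_yD|\leq\frac{h_1^2+h_2^2}{2y^2}\leq\frac{KV^2}{y^2}.
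\end{align}
Since $V$ is bounded, $D$ has a limit $D_\infty$ as $y\to\infty$ along each vertical line. This limit is independent of $x$, by (\ref{harnack}) and because $\theta\to\pi$.

We estimate $D_\infty$ on the vertical line through $c:=-G/2$. We have $\phi_3(c)=0$, while $f_1(c)$ and $f_2(c)$ are real and nonnegative. Thus (B3) gives
\begin{align*}
2\left(b_1f_1(c)+b_2f_2(c)\right)\leq1-b_1^2-b_2^2=\varepsilon^2.
\end{align*}
For $j=1,2$, (\ref{harnack}) gives $h_j(c+iy)\leq yf_j(c)$. Therefore $V(c+iy)\leq2y/G$. Since $D(c)=0$, integrating (\ref{Dy}) yields
\begin{align*}
|D(c+iG)|\leq\frac{4K}{G}.
\end{align*}

Wherever $|D|\leq1$, we have $V\leq3$, and so $|\partial_yD|\leq9K/y^2$. By continuity, $|D(c+iy)|\leq13K/G\leq1/10$ for all $y\geq G$. Thus $|D_\infty|\leq1/10$. The same argument, applied downward from infinity along any vertical line, gives
\begin{align*}
|D(x+iy)|\leq\frac1{10}+\frac{9K}{y}\leq\frac15\qquad\text{for }y\geq90K.
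\end{align*}
This proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}
For small $\varepsilon$, Lemma \ref{gap} shows that
\begin{align*}
V\leq2\quad\text{for }y\geq y_0,\qquad V(x+iy_0)\geq\frac\pi4-\frac15>\frac12\quad\text{for }x\geq0.
\end{align*}
Since $u_1$ and $u_2$ increase with $y$, the first inequality bounds $h_1$ and $h_2$ on all of $\HH$, independently of $\varepsilon$. Together with (\ref{long}), it also bounds from above the length $\ell$ of every interval in $(0,\infty)$. If such an interval has $\ell\leq y_0$, then Lemma \ref{short} gives a point $c>0$ with
\begin{align*}
\frac12\leq V(c+iy_0)\leq W(c+iy_0)\leq4\sqrt{\ell y_0}.
\end{align*}
So these lengths are also bounded from below, independently of $\varepsilon$.

Now let $\varepsilon\to0$. Then $G\to\infty$, and a subsequence of the colorings converges to a coloring as in (1). By (\ref{explicit}), $u_3\to2\re\sqrt{-\zeta}$ locally uniformly, and this limit has positive $y$-derivative on $\HH$. Lemma \ref{compact} therefore gives a balanced triple $u$ of type $a$ satisfying (1) and (2).

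By Proposition \ref{surface}, $\Sigma(u)$ is a connected, properly embedded, non-orientable minimal surface of infinite genus that lies in no hyperplane. By Lemma \ref{tangent}, its tangent cone at infinity is the pair of planes $\mathbf{C}_a$.

Finally, suppose that the translation by $v$ preserves $\Sigma(u)$. Since $|p_3|\leq2\sqrt{|p|}$ on the surface, we have $v_3=0$. Hence the translation preserves
\begin{align*}
\Sigma(u)\cap\{p_3=0\}=\bigcup_{\gamma\in\Gamma}\gamma X\left([0,\infty)\right).
\end{align*}
This set is nonempty, lies within bounded distance of the axis, and is contained in $\{p_0\geq0\}$. It follows that $v=0$, which completes the proof.\qed

\begin{rmk}\normalfont
The freedom of Theorem \ref{thm1} is not available to balanced triples of type $(a_1,a_2,0)$, because no bounded interval can have color $3$. Indeed, at a maximum point $c$ of $u_3$ on such an interval, we would have
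\begin{align*}
\phi_1(c)^2+\phi_2(c)^2=1=a_1^2+a_2^2,\qquad\phi_j(c)\geq a_j.
\end{align*}
Hopf's lemma would then give $h_1\equiv h_2\equiv0$. This is impossible, since $h_1$ or $h_2$ is positive on an adjacent interval.
\end{rmk}

\end{document}
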